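# Tight inapproximability of implicational bases, minimum keys and target sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $n^{\varepsilon}$, how well an implicational base (a pure Horn formula) on $n$ elements can be shortened in polynomial time. For every $\varepsilon>0$, it is NP-hard to approximate the size of an optimum base or the minimum number of clauses within $n^{1-\varepsilon}$, and the minimum number of literals within $n^{2-\varepsilon}$. These exponents match the 1993 algorithms of Hammer and Kogan. The best previous lower bound was $2^{\log^{1-o(1)}n}$.

The factor $n^{1-\varepsilon}$ persists for convex geometries. For semidistributive lattices, the $E$-base yields a logarithmic approximation, which is optimal up to a constant. We also prove $n^{1-\varepsilon}$ NP-hardness for Minimum Key, Target Set Selection, and Minimum Monotone Satisfying Assignment on circuits.

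## 1. Introduction

A *base* $\Sigma$ on a finite set $S$ is a set of implications $A\to B$ with $A,B\subseteq S$. A set $X$ is *closed* if $A\subseteq X$ implies $B\subseteq X$ for every implication. Write $\mathrm{cl}(X)$ for the least closed superset of $X$, and say that $X$ *spans* $\mathrm{cl}(X)$. Two bases are *equivalent* if they have the same closed sets. A *key* is a set spanning $S$, and $\kappa(\Sigma)$ is the least size of a key.

A central aim of the theory is to find short bases. Adaricheva and Vilmin [AV], for example, show that the $E$-base of a semidistributive lattice is valid and has the fewest possible implications. They also show that validity can fail for convex geometries.

The number of implications can always be minimized in polynomial time [Ma]. The five standard measures of length are all NP-hard to minimize [Ma, ADS, HK]:

$$
\text{(BA)}\ \sum|A|,\quad \text{(C)}\ \sum|B|,\quad \text{(BC)}\ \sum(1+|B|),\quad \text{(TA)}\ \sum(|A|+|B|),\quad \text{(L)}\ \sum(|A|+1)|B|.
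$$

A base minimizing (TA) is called *optimum*. The measures (C) and (L) count the clauses and literals of the associated Horn formula.

### Previous results

Let $n=|S|$. The first four measures can be approximated within $n-1$, and (L) within $\binom n2$ [HK]. Boros, Čepek and Makino [BCM] recently improved the ratio for (C) to $(\frac14+\delta)n$.

Bhattacharya, DasGupta, Mubayi and Turán [BDMT] ruled out the ratio $2^{\log^{1-\varepsilon}n}$ unless NP has quasi-polynomial algorithms. Boros and Gruber [BG] proved NP-hardness within $2^{\log^{1-o(1)}n}$. These are the best lower bounds recorded in [BCM] in November 2026, and both are $n^{o(1)}$. Exact optimization is NP-hard for bounded closure systems [AN] and for convex geometries [Bi].

Three related problems have a similar history.

* *Minimum Key* is NP-hard [LO].
* *Minimum Monotone Satisfying Assignment* (MMSA) asks for a minimum-weight input accepted by a circuit of AND and OR gates [ABMP]. It is NP-hard to approximate within $2^{\log^{1-o(1)}n}$ [DS], where $n$ is the circuit size. Hardness within $n^{1/3-\varepsilon}$ was known under a planted dense subgraph conjecture [CNW]; see also [CMV]. Umans [Um] proved polynomial hardness for a variant in which the circuit computes a monotone function but may use negations.
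* *Target Set Selection* is hard within $2^{\log^{1-\varepsilon}n}$ unless NP has quasi-polynomial algorithms [Ch]. It is hard within $n^{1/2-\varepsilon}$ under the planted conjecture [CNW].

To my knowledge, NP-hardness within a fixed power of $n$ was not known for any of these problems.

### New results

All reductions are deterministic. The hardness statements apply even to estimating the optimum value.

**Theorem 1 (keys).** Fix $0<\varepsilon<1/2$. Given a base on $n$ elements with at most $3n$ implications, each of the form $\{x,y\}\to z$ with $x\ne y$, it is NP-hard to distinguish $\kappa\le n^{\varepsilon}$ from $\kappa\ge n^{1-\varepsilon}$.

**Theorem 2 (all five measures).** Fix $\varepsilon>0$. Given a base on $n$ elements, it is NP-hard to approximate the minimum of (BA), (C), (BC) or (TA) over equivalent bases within $n^{1-\varepsilon}$. It is NP-hard to approximate the minimum of (L) within $n^{2-\varepsilon}$. This holds even when all singletons are closed.

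By [HK], every exponent in Theorem 2 is best possible.

**Theorem 3 (classes of lattices).** The input is a base of a standard closure space on $n$ elements.

1. For convex geometries, (C), (BC), (TA) and (L) are NP-hard to approximate within $n^{1-\varepsilon}$, for every $\varepsilon>0$.
2. Suppose the lattice is join-semidistributive and its $E$-base is valid. Then one can compute in polynomial time a base within $1+\ln n$ of the minimum for (BA), (C), (BC) and (TA) simultaneously. This covers semidistributive lattices by [AV] and lower-bounded lattices by [ANR].
3. For semidistributive lattices, (C), (BC) and (TA) are NP-hard to approximate within $c\ln n$, for some constant $c>0$.

Convex geometries are join-semidistributive. Thus one semidistributive law leaves optimum bases essentially inapproximable, while both laws bring the threshold down to $\Theta(\log n)$.

**Theorem 4.** For every $\varepsilon>0$, the following are NP-hard to approximate within $n^{1-\varepsilon}$:

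1. MMSA for fan-in-two circuits, where $n$ is the total number of inputs and gates;
2. Target Set Selection in undirected $n$-vertex graphs with thresholds 1 and 2.

### Method

As in [Um], an unbalanced expander encodes satisfying assignments as small sets, so that even a much larger set contains few encodings. We encode every prefix of an assignment, which allows decoding by breadth-first search.

The difficulty is that implications cannot express negation. Section 2 shows that a *monotone* circuit can run this search. It stores the current strings in many hash tables. Collisions may corrupt a table, but can only enlarge its entries, and at least one table has no collision. Intersecting the updates proposed by all tables therefore gives exactly the right update.

Section 3 places copies of this circuit on the lines of a finite geometry. This makes the gap nearly as large as the whole instance.

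The only substantial external result needed for Theorems 1, 2, 3(1) and 4 is the expander construction of [GUV]. These proofs do not use the PCP theorem.

## 2. Monotone circuits can run a search of bounded width

A *monotone circuit* has AND and OR gates of fan-in two and, for now, constants. Larger conjunctions and disjunctions are built as trees. We identify a Boolean vector with the set of its true coordinates.

Let $\varphi$ be a CNF in $N$ variables. Let $\Gamma_1,\dots,\Gamma_D$ map binary strings of length at most $N$ to $[m]=\{1,\dots,m\}$. Assume that these maps are given by Boolean circuits, one for each length.

For $Y\subseteq[m]$, call a string $w$ *covered* by $Y$ if $\Gamma_d(w)\in Y$ for all $d$. Let $X_j(Y)$ be the set of strings of length $j$ all of whose nonempty prefixes are covered. In particular, $X_0(Y)$ consists of the empty string.

**Lemma 5.** Given these data and an integer $\ell\ge1$, one can construct a monotone circuit $\mathcal M$ with input $Y\subseteq[m]$ such that:

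1. if $X_N(Y)$ contains a satisfying assignment of $\varphi$, then $\mathcal M$ accepts $Y$;
2. if it contains none, and $|X_j(Y)|\le\ell$ for all $j$, then $\mathcal M$ rejects $Y$.

The running time is polynomial in $\ell$, $m$ and the size of the data.

*Proof.* **Hashing.** Choose a prime $p$ with $N\ell^2<p\le2N\ell^2$. For $z\in\mathbb F_p$, put $h_z(w)=\sum_i w_iz^i$. Two distinct strings of the same length $j\le N$ collide for at most $N$ values of $z$. Hence, on any set of at most $\ell$ strings of length $j$, some $h_z$ is injective.

**Records.** A *record* of length $j$ is a subset of $\{*\}\cup([j]\times\{0,1\})$. It is represented by $2j+1$ wires. The record of a string $w$ of length $j$ is

$$\langle w\rangle=\{*\}\cup\{(i,w_i):i\in[j]\}.$$

Given a Boolean circuit $f$ on $j$ bits, push its negations to the inputs by De Morgan's laws. Replace $w_i$ by the wire $(i,1)$ and $\neg w_i$ by the wire $(i,0)$, and conjoin the output with the wire $*$. This standard dual-rail construction gives a monotone circuit $f^+$ of linear size satisfying

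$$f^+(\langle w\rangle)=f(w),\qquad f^+(R)=0\ \text{ if } *\notin R.$$

For each length and all $z',a'\in\mathbb F_p$, define

$$
P_{z',a'}(R,Y)=[h_{z'}=a']^+(R)\ \wedge\ \bigwedge_{d=1}^D\ \bigvee_{i=1}^m\Big([\Gamma_d=i]^+(R)\wedge[i\in Y]\Big).
$$

This is a monotone circuit in $(R,Y)$. It vanishes when $*\notin R$. On $R=\langle w\rangle$, it is true exactly when $h_{z'}(w)=a'$ and $w$ is covered.

**The circuit.** We compute records $T_j(z,a)$ of length $j$ for $0\le j\le N$ and $z,a\in\mathbb F_p$. Start with $T_0(z,0)=\{*\}$ and $T_0(z,a)=\varnothing$ for $a\ne0$. For $j\ge1$, put

$$
\begin{aligned}
R_j(z,a,b)&=T_{j-1}(z,a)\cup\{(j,b)\},\\
G_j(z;z',a')&=\bigcup\big\{R_j(z,a,b):\ a\in\mathbb F_p,\ b\in\{0,1\},\ P_{z',a'}(R_j(z,a,b),Y)=1\big\},\\
T_j(z',a')&=\bigcap_{z\in\mathbb F_p}G_j(z;z',a').
\end{aligned}
$$

These operations are monotone. Indeed, wire $e$ of $T_j(z',a')$ is

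$$\bigwedge_z\ \bigvee_{a,b}\Big(P_{z',a'}(R_j(z,a,b),Y)\wedge[e\in R_j(z,a,b)]\Big).$$

The output of $\mathcal M$ is

$$\bigwedge_z\ \bigvee_a\ \varphi^+(T_N(z,a)).$$

There are $O(Np^4)$ copies of the circuits $P$, so the construction takes polynomial time.

**Correctness.** Fix $Y$ and write $X_j=X_j(Y)$. Define the ideal tables by

$$T_j^\circ(z,a)=\bigcup\{\langle w\rangle:w\in X_j,\ h_z(w)=a\}.$$

Clearly $T_0=T_0^\circ$. We prove two claims by induction on $j$.

*Claim A: $T_j\supseteq T_j^\circ$ entrywise.*

Let $wb\in X_j$ and $a'=h_{z'}(wb)$. For every $z$, the induction hypothesis gives $R_j(z,h_z(w),b)\supseteq\langle wb\rangle$. By monotonicity, this record passes $P_{z',a'}$. Thus $\langle wb\rangle\subseteq G_j(z;z',a')$ for every $z$, which proves the claim.

*Claim B: if all $|X_j|\le\ell$, then $T_j=T_j^\circ$.*

Choose $z$ with $h_z$ injective on $X_{j-1}$. By induction, the nonempty records $T_{j-1}(z,a)$ are exactly the records $\langle w\rangle$ with $w\in X_{j-1}$. An extension of an empty record lacks $*$ and fails every test. The record $\langle wb\rangle$ passes $P_{z',a'}$ exactly when $wb\in X_j$ and $h_{z'}(wb)=a'$. Hence, for all $z',a'$,

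$$T_j(z',a')\subseteq G_j(z;z',a')=T_j^\circ(z',a').$$

Claim A gives equality.

Now suppose $w\in X_N$ satisfies $\varphi$. By Claim A, $\varphi^+(T_N(z,h_z(w)))=1$ for every $z$. This proves (1).

Under the hypotheses of (2), choose $z$ with $h_z$ injective on $X_N$. By Claim B, each $T_N(z,a)$ is empty or is the record of a non-satisfying assignment. The disjunction for this $z$ is false, which proves (2). ∎

We use the following theorem, with its error parameter set to $1/2$.

**Theorem (Guruswami, Umans and Vadhan [GUV]).** Fix $\alpha>0$. For all $\nu$ and $2\le\ell\le2^\nu$, there is a map $\Gamma:\{0,1\}^\nu\times[D]\to[m]$, computable in time polynomial in $\nu$, with

$$D=O_\alpha\big((\nu\log\ell)^{1+1/\alpha}\big),\qquad m\le D^2\ell^{1+\alpha},$$

such that $|\Gamma(X\times[D])|\ge D\ell/2$ whenever $|X|=\ell$.

**Proposition 6.** Fix $0<\delta\le1/8$. There are a constant $c=c(\delta)$ and a polynomial-time algorithm with the following property. Given a sufficiently long 3-CNF $\varphi$, it outputs a power of four $q\ge|\varphi|$ and a monotone circuit $\mathcal M$ without constants. The circuit has $q$ inputs and between $q$ and $q^c$ gates, and:

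* if $\varphi$ is satisfiable, $\mathcal M$ accepts a set of size at most $q^\delta$;
* otherwise, $\mathcal M$ accepts no set of size less than $q^{1-\delta}$.

*Proof.* Add unused variables so that their total number is $N=|\varphi|$. Put $\alpha=\delta/4$ and $\nu=N+1$. For every $2\le \ell\le2^\nu$, the degree in the expander theorem satisfies $ND\le N^{c_0}$, where $c_0$ depends only on $\alpha$.

Take $\ell=N^{\lceil c_0/\alpha\rceil}$, which is at most $2^\nu$ for large $N$. Then $ND\le\ell^\alpha$ and $m\le\ell^{1+3\alpha}$. Let $q$ be the least power of four with $q\ge\max(m,\ell)$. For large $N$ we have $\ell\le q\le\ell^{1+\delta}$, and therefore

$$ND\le q^\delta,\qquad q^{1-\delta}\le\ell/2.$$

Apply Lemma 5 with $\Gamma_d(w)=\Gamma(w10^{N-|w|},d)$, regarded as an element of $[q]$. The padding $w\mapsto w10^{N-|w|}$ is injective.

If $x$ satisfies $\varphi$, let $Y$ consist of all $\Gamma_d(w)$ for nonempty prefixes $w$ of $x$. Then $1\le|Y|\le ND$ and $x\in X_N(Y)$, so $Y$ is accepted.

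Suppose instead that $\varphi$ is unsatisfiable and $|Y|<\ell/2$. By expansion, $Y$ covers fewer than $\ell$ strings. Hence $Y$ is rejected.

Finally, add gates computing the OR and the AND of all inputs, and use them in place of the constants 1 and 0. This changes no value when $\varnothing\ne Y\ne[q]$, and the new circuit rejects $\varnothing$. It has at least $q$ gates and has size polynomial in $q$. ∎

## 3. Proof of Theorem 1

Two obstacles remain. The circuit is much larger than its number of inputs. Also, once gates become elements of a closure space, a key may contain gates directly. One construction deals with both.

Put $\delta=\varepsilon/4$ and take $c$ from Proposition 6. Then fix an integer $t\ge(c+4)/\varepsilon$. Note that $c$ does not depend on $t$. Given $\varphi$, construct $q$ and $\mathcal M$, and let $s$ be the number of gates of $\mathcal M$. By padding $\varphi$, we may assume that $q$ is large in terms of $t$.

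### Lines

Let $F=\mathbb F_q$, $U=F^t$ and $V=F\times U$. Each $v=(a,u)\in V$ also names a line $\Lambda_v=\{\lambda_v(b):b\in F\}$, where

$$\lambda_v(b)=\big(b,\ u+b(a,a^2,\dots,a^t)\big).$$

For fixed $a$, these lines partition $V$ and have direction $d_a=(1,a,\dots,a^t)$. The point–line incidence graph is a Wenger graph [We]. We need the following standard spectral estimate.

**Lemma 7.** Let $g>0$ and $Z\subseteq V$ with $|Z|\le gq^t/2$. At most $4tq|Z|/g^2$ elements $v\in V$ satisfy $|\Lambda_v\cap Z|\ge g$.

*Proof.* Put $f=\mathbf 1_Z-|Z|/|V|$. Then $f$ is orthogonal to the constants, and $\|f\|^2\le|Z|$ in the Euclidean norm. Let $\Pi_a$ average a function over each line of direction $d_a$.

The characters $\chi_\xi(x)=(-1)^{\operatorname{Tr}(\xi\cdot x)}$, for $\xi\in F^{t+1}$, form an orthogonal basis. The operator $\Pi_a$ fixes $\chi_\xi$ if $\xi\cdot d_a=0$ and annihilates it otherwise. For $\xi\ne0$, the expression $\xi\cdot d_a$ is a nonzero polynomial in $a$ of degree at most $t$. Hence $\sum_a\|\Pi_af\|^2\le t\|f\|^2$, and

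$$\sum_{v\in V}\Big(|\Lambda_v\cap Z|-\frac{|Z|}{q^t}\Big)^2=q\sum_a\|\Pi_af\|^2\le tq|Z|.$$

Each $v$ in the statement contributes at least $g^2/4$ to the left side. ∎

### The base

Since $q$ is a power of four, we can write $U=W_1\oplus\dots\oplus W_{2t}$ with additive subgroups $W_i$ of size $\sqrt q$. Put $W=\bigcup_iW_i$ and $r=|W|\le2t\sqrt q$. Let $U$ act on $V$ by $(a,u)+w=(a,u+w)$. Then

$$\lambda_{v+w}(b)=\lambda_v(b)+w.\tag{1}$$

Index the inputs of $\mathcal M$ by $F$. For each $v\in V$, take a copy $\mathcal M_v$ whose input $b$ is the point $\lambda_v(b)$. The ground set $S_0$ consists of $V$ and the gates of all copies. The base $\Sigma_0$ has two kinds of implications.

* **Gate implications.** An AND gate $z$ with inputs $x,y$ gives $\{x,y\}\to z$. An OR gate gives $x\to z$ and $y\to z$.
* **Feedback implications.** The output gate of $\mathcal M_v$ implies the point $v+w$, for each $w\in W$.

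For $Z\subseteq V$, define

$$\Phi(Z)=\big\{v:\ \mathcal M\text{ accepts }\{b:\lambda_v(b)\in Z\}\big\}+W.$$

The map $\Phi$ is monotone, and $\Phi(Z)\subseteq\mathrm{cl}(Z)$. Also, $V$ is a key, because $\mathcal M$ has no constants.

### The satisfiable case

Let $\mathcal M$ accept $Y\subseteq F$ with $|Y|\le q^\delta$. Define sets backwards by

$$A_{2t}=F\times\{0\},\qquad A_{i-1}=\{\lambda_v(b):v\in A_i,\ b\in Y\}.$$

Put $U_i=W_1+\dots+W_i$, with $U_0=\{0\}$. By (1), every copy indexed by $A_i+U_{i-1}$ accepts when the points of $A_{i-1}+U_{i-1}$ are true. Consequently,

$$\Phi(A_{i-1}+U_{i-1})\supseteq A_i+U_{i-1}+W_i=A_i+U_i.$$

Since $A_{2t}+U_{2t}=V$, we obtain

$$\Phi^{2t}(A_0)=V,\qquad |A_0|\le q^{1+2t\delta}.\tag{2}$$

In particular, $A_0$ is a key.

### The unsatisfiable case

Put $g=q^{1-\delta}\ge q^{7/8}$. For large $q$ we have $4r\le g$ and $8tqr\le g^2$. A copy accepts only if at least $g$ of its inputs are true. Lemma 7 therefore gives

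$$|Z|\le2rq^t\quad\Longrightarrow\quad|\Phi(Z)|\le r\cdot\frac{4tq|Z|}{g^2}\le\frac{|Z|}2\le rq^t.\tag{3}$$

Let $X\subseteq S_0$ have at most $q^t$ elements. Call a copy *touched* if one of its gates lies in $X$. Let $Z_0$ be the union of $X\cap V$ and the sets $v+W$ for touched copies $\mathcal M_v$. Then $|Z_0|\le rq^t$.

Put $Z_{i+1}=Z_0\cup\Phi(Z_i)$. This sequence increases, and (3) shows by induction that $|Z_i|\le2rq^t$. Its limit $Z$ satisfies

$$Z\supseteq Z_0\cup\Phi(Z),\qquad |Z|\le2rq^t<|V|.$$

Consider the set consisting of $Z$, all gates of touched copies, and all gates of untouched copies that evaluate to true on $Z$. It contains $X$ and satisfies every gate implication. It satisfies the feedback implications because $Z\supseteq Z_0\cup\Phi(Z)$. It is therefore closed, and it omits a point of $V$. Thus $X$ is not a key, and

$$\kappa(\Sigma_0)>q^t.\tag{4}$$

### Parameters

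Add a new element $e_0$ and insert it into every one-element premise. Call the resulting base $\Sigma$ and its ground set $S$. Every key contains $e_0$, and in the presence of $e_0$ the implications act as before. Hence $\kappa(\Sigma)=\kappa(\Sigma_0)+1$.

The number of elements is $n=q^{t+1}(s+1)+1$, so $q^t\le n\le q^{t+c+2}$. Since $r\le q\le s$, there are at most $q^{t+1}(2s+r)\le3n$ implications. The construction takes polynomial time for fixed $\varepsilon$.

By the choice of $t$, in the satisfiable case

$$\kappa(\Sigma)\le q^{2+\varepsilon t/2}\le q^{\varepsilon t}\le n^\varepsilon.$$

In the unsatisfiable case, $\kappa(\Sigma)>q^t\ge n^{1-\varepsilon}$. This proves Theorem 1. ∎

**Remark.** Call a set of implications *acyclic* if some linear order puts each conclusion after all elements of its premise. The base $\Sigma$ is the union of two acyclic sets: its gate implications $\Sigma'$ and its feedback implications $\Sigma''$.

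## 4. From keys to lengths of bases

We force every equivalent base to write down a key many times. Repetition of this kind is also used in [BDMT, BG].

**Lemma 8.** Let $\Sigma$ be a base on $S$ with closure operator $\mathrm{cl}$. Let $\psi$ be a closure operator on a larger set, and let $C\supseteq S$ satisfy $\psi(C\setminus S)=C$. Suppose that

$$\psi(A)\cap S\subseteq\mathrm{cl}(A\cap S)\quad\text{whenever }A\subseteq C\text{ and }\psi(A)\ne C.$$

Then, in every base of $\psi$, the implications whose premises span $C$ have at least $\kappa(\Sigma)$ conclusion elements in total.

*Proof.* Let $H$ be the set of elements of $S$ in these conclusions, and put $X=(C\setminus S)\cup\mathrm{cl}(H)$. Consider an implication $A\to B$ of the base with $A\subseteq X$. We have $B\subseteq\psi(A)\subseteq C$.

If $A$ spans $C$, then $B\cap S\subseteq H$. Otherwise, $B\cap S\subseteq\mathrm{cl}(A\cap S)\subseteq\mathrm{cl}(H)$. In both cases $B\subseteq X$. Thus $X$ is $\psi$-closed. It contains $C\setminus S$, so $X=C$, and $H$ is a key of $\Sigma$. ∎

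For the rest of this section, $\Sigma$ is the base constructed in Section 3. It has $n$ elements and key number $\kappa\ge1$.

### Proof of Theorem 2

Take disjoint copies $(S_1,\Sigma_1)$ and $(S_2,\Sigma_2)$ of $(S,\Sigma)$, and new elements $\tau_1,\dots,\tau_n$. On these $3n$ elements, define

$$\Psi=\Sigma_1\cup\Sigma_2\cup\{S_1\cup\{\tau_i\}\to S_2:\ i\in[n]\}.$$

All premises have at least two elements, so all singletons are closed.

Put $C_i=S_1\cup S_2\cup\{\tau_i\}$. A set $A\subseteq C_i$ spans $C_i$ exactly when $\tau_i\in A$ and $A\cap S_1$ is a key of $\Sigma_1$. Otherwise, its closure is obtained by closing separately in $S_1$ and $S_2$. Lemma 8 therefore applies to $S_2\subseteq C_i$.

In every base equivalent to $\Psi$, the implications with premises spanning $C_i$ thus have at least $\kappa$ conclusion elements in total. Each of their premises has more than $\kappa$ elements. Different values of $i$ give disjoint groups of implications. Hence (BA), (C), (BC) and (TA) are at least $n\kappa$, and (L) is at least $n\kappa^2$.

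Conversely, let $K_1,K_2$ be minimum keys of the two copies. Replacing the last $n$ implications by $K_1\cup\{\tau_i\}\to K_2$ gives an equivalent base. The two copies of $\Sigma$ contribute at most $18n$ to any measure. So the first four minima lie in $[n\kappa,21n\kappa]$, and the minimum of (L) lies in $[n\kappa^2,21n\kappa^2]$.

Theorem 1 now gives NP-hard gaps of $n^{1-2\varepsilon}/21$ and $n^{2-4\varepsilon}/21$ on $3n$ elements. Since $\varepsilon$ is arbitrary, Theorem 2 follows. ∎

### Proof of Theorem 3(1)

A closure space is a *convex geometry* if $\varnothing$ is closed and every proper closed set can be enlarged by one element to a closed set.

Add to $S$ the *guards* $a_1,\dots,a_n,b_1,\dots,b_n$. For all $i,j$, take the implications

$$
\begin{aligned}
A\cup\{a_i\}&\to x&&\text{for }(A\to x)\in\Sigma',\\
A\cup\{b_j\}&\to x&&\text{for }(A\to x)\in\Sigma'',\\
\{a_i,b_j\}&\to S.
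\end{aligned}
$$

We check that this is a convex geometry. The empty set and all singletons are closed. Let $X$ be a proper closed set. If $S\subseteq X$, any missing guard can be added.

Otherwise, $X$ contains guards of at most one kind. All implications applicable to subsets of $X\cup S$ then come from one of the acyclic sets $\Sigma',\Sigma''$. Let $x$ be the last element of $S\setminus X$ in the corresponding order. An applicable implication with $x$ in its premise has a later conclusion, which already lies in $X$. Hence $X\cup\{x\}$ is closed.

Lemma 8 applies to each of the $n^2$ sets $S\cup\{a_i,b_j\}$. Indeed, a subset that does not span this set lacks one of the two guards, so only guarded implications of $\Sigma$ act on it. Each of (C), (BC), (TA) and (L) is therefore at least $n^2\kappa$.

Conversely, replace $\{a_i,b_j\}\to S$ by $\{a_i,b_j\}\to K$, where $K$ is a minimum key of $\Sigma$. This gives an equivalent base of measure at most $12n^2+3n^2\kappa\le15n^2\kappa$. Theorem 1 completes the proof. ∎

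## 5. The $E$-base and semidistributive lattices

We follow the terminology of [AV]. A closure space is *standard* if $\mathrm{cl}(x)\setminus\{x\}$ is closed for every $x$. Its lattice is *join-semidistributive* if $a\vee b=a\vee c$ implies $a\vee b=a\vee(b\wedge c)$. It is *semidistributive* if the dual law also holds. Write ${\uparrow}x=\{y:x\in\mathrm{cl}(y)\}$.

A set $Q$ is *quasi-closed* if $X\subseteq Q$ and $\mathrm{cl}(X)\subsetneq\mathrm{cl}(Q)$ imply $\mathrm{cl}(X)\subseteq Q$. A closed set $C$ is *essential* if it has a quasi-closed spanning set other than itself. The minimal such spanning sets are *pseudo-closed*.

By forward chaining, a spanning set of $C$ is quasi-closed exactly when it satisfies all input implications $A\to B$ with $\mathrm{cl}(A)\subsetneq C$. This can be tested in polynomial time.

The *$E$-base* consists of all implications $y\to x$ with $x\in\mathrm{cl}(y)\setminus\{y\}$, together with the implications $A\to x$ for $E$-generators $A$ of $x$ [AV, Definition 1]. It is *valid* if it is a base of the space. The only property of $E$-generators that we need is (F3) below.

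* **(F1)** The pseudo-closed sets can be computed from any base in polynomial time. For each pseudo-closed set $P$, every base has a premise $A\subseteq P$ spanning $\mathrm{cl}(P)$. See [Wi].
* **(F2)** Suppose the lattice is join-semidistributive. Each essential set $C$ then has a unique pseudo-closed spanning set $P_C$ [AN, Proposition 49]. Each closed set $C$ has a canonical spanning set $J_C$, such that $X\subseteq C$ spans $C$ exactly when $X$ meets ${\uparrow}x$ for every $x\in J_C$ [JK].
* **(F3)** If $A$ is an $E$-generator of $x$ and $C=\mathrm{cl}(A)$, then $C\setminus{\uparrow}x$ is quasi-closed and spans $C$ [AV, Lemma 2].

### Proof of Theorem 3(2)

Meunier, Nourine and Vilmin [MNV] describe optimum conclusions in convex geometries as minimum hitting sets. We use the same viewpoint. Validity of the $E$-base will ensure that there are at most $n$ sets to hit.

For an essential set $C$, call $H\subseteq C$ *sufficient* if $C$ is the only quasi-closed spanning set of $C$ containing $H$. Let $\beta_C$ be the least size of a sufficient set. Let $\alpha_C$ be the least size of a subset of $P_C$ spanning $C$.

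**Lower bound.** In any base, let $H$ be the union of the conclusions whose premises span $C$. A quasi-closed spanning set of $C$ containing $H$ satisfies every implication, so it equals $C$. Thus $H$ is sufficient. Together with (F1), this shows that every base has at least one implication per essential set, and

$$\text{(BA)}\ge\sum_C\alpha_C,\qquad\text{(C)}\ge\sum_C\beta_C.$$

**Construction.** For each essential $C$, choose $A_C\subseteq P_C$ spanning $C$ and a sufficient set $H_C$. We claim that the implications $A_C\to H_C$ form a base.

They all hold in the space. Suppose a non-closed set $X$ satisfies them, and choose it with $C=\mathrm{cl}(X)$ minimal. Let $X'\subseteq X$ with $\mathrm{cl}(X')\subsetneq C$. The set $X\cap\mathrm{cl}(X')$ satisfies the implications and spans $\mathrm{cl}(X')$. By minimality it is closed, so $\mathrm{cl}(X')\subseteq X$.

Hence $X$ is quasi-closed, $C$ is essential, and $A_C\subseteq P_C\subseteq X$. It follows that $H_C\subseteq X$. Sufficiency gives $X=C$, a contradiction.

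It remains to approximate $\alpha_C$ and $\beta_C$. We express each as a hitting set problem with at most $n$ explicitly computable sets. The greedy algorithm then achieves ratio $1+\ln n$.

**Premises.** For a closed set $C$, put

$$I_C=\{x\in C:\ C\setminus{\uparrow}x\text{ does not span }C\}.$$

Every spanning set meets ${\uparrow}x$ for each $x\in I_C$. By (F2), $J_C\subseteq I_C$, so the converse holds too. This gives the hitting set problem for $\alpha_C$, with elements restricted to $P_C$.

**Conclusions when $C=\mathrm{cl}(y)$ for some $y$.** The quasi-closed spanning sets are the sets $\{y\}\cup C'$ with $C'\subseteq C\setminus\{y\}$ closed. Thus $H$ is sufficient exactly when $H\setminus\{y\}$ spans the closed set $C\setminus\{y\}$. The preceding paragraph applies.

**Conclusions for all other $C$.** Put

$$E_C=\{x\in C:\ C\setminus{\uparrow}x\text{ is quasi-closed and spans }C\}.$$

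We claim that $H$ is sufficient exactly when it meets ${\uparrow}x$ for every $x\in E_C$. Necessity is immediate.

For the converse, let $Q\supseteq H$ be a quasi-closed spanning set of $C$. No singleton spans $C$, so $\mathrm{cl}(y)\subseteq Q$ for all $y\in Q$. In particular, $E_C\subseteq Q$.

Let $A\subseteq Q$ be an $E$-generator of $x$. If $\mathrm{cl}(A)\subsetneq C$, then $x\in Q$ by quasi-closedness. If $\mathrm{cl}(A)=C$, then $x\in E_C\subseteq Q$ by (F3). Thus $Q$ satisfies the whole $E$-base. By validity, $Q$ is closed, so $Q=C$. ∎

### Proof of Theorem 3(3)

Set Cover is NP-hard to approximate within some constant times the logarithm of the instance size [RS]. Let nonempty sets $F_1,\dots,F_m$ cover a universe $\Omega$, with minimum cover size $k$. On $S=\Omega\cup\{p_0,y_1,\dots,y_m\}$, take the base

$$\Sigma=\{y_j\to F_j,\quad F_j\cup\{p_0\}\to y_j\ :\ j\in[m]\}.$$

Every key contains $p_0$. An element $y_j$ can be derived only when $F_j$ is already present. Hence a key must cover $\Omega$ by its own elements of $\Omega$ and by the sets $F_j$ for which it contains $y_j$. It follows that $\kappa(\Sigma)=k+1$.

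Let $\rho$ be the (TA) measure of $\Sigma$. Add elements $\tau_1,\dots,\tau_\rho$ and implications $\tau_i\to S$, and call the new ground set $\widehat S$. Lemma 8, applied to the sets $S\cup\{\tau_i\}$, shows that (C), (BC) and (TA) are at least $\rho(k+1)$. Using a minimum key as each new conclusion gives the upper bound $3\rho(k+1)$. The space is standard and has polynomial size, so it remains to check semidistributivity.

Write $x\updownarrow M$ if $M$ is a maximal closed set avoiding $x$ and contains $\mathrm{cl}(x)\setminus\{x\}$. The lattice is semidistributive exactly when $\updownarrow$ is a bijection between elements and meet-irreducible closed sets [FJN, Corollary 2.55 and Theorem 2.56].

For each $x$, there is a largest closed set containing $\mathrm{cl}(x)\setminus\{x\}$ and avoiding $x$. It is

$$M_{y_j}=S\setminus\{y_j,p_0\},\qquad M_x=\widehat S\setminus{\uparrow}x\quad\text{for all other }x.$$

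Thus $x\updownarrow M$ holds exactly when $M=M_x$, and these sets are pairwise distinct. Every meet-irreducible $M$ occurs: if $M^*$ is its unique upper cover, choose $x\in M^*\setminus M$ with $\mathrm{cl}(x)$ minimal. So $\updownarrow$ is a bijection. ∎

## 6. Proof of Theorem 4

**MMSA.** In the notation of Section 3, build the monotone circuit that takes $Z\subseteq V$ and tests whether $\Phi^{2t}(Z)=V$. Its size is $O(t|V|(s+r))=O(n)$, since $t$ is constant.

If $\varphi$ is satisfiable, (2) gives an accepted set of size at most $n^\varepsilon$. Every accepted set is a key of $\Sigma_0$. If $\varphi$ is unsatisfiable, (4) therefore shows that every accepted set has size at least $n^{1-\varepsilon}$. Since $\varepsilon$ is arbitrary, part (1) follows.

**Target Set Selection.** In this problem, a vertex becomes active once its number of active neighbours reaches its threshold. A *target set* is an initially active set that eventually activates all vertices. The goal is to find a smallest one.

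We use the one-way gadget of Chen [Ch]. A *diode* from $u$ to $v$ has three new vertices $a,b,c$, with thresholds $1,1,2$, and edges $ua,ub,ac,bc,cv$.

Take $\Sigma$ from Theorem 1 and make each element a vertex of threshold 1. For each implication $\{x,y\}\to z$, add a vertex $w$ of threshold 2 and diodes from $x$ to $w$, from $y$ to $w$, and from $w$ to $z$. The graph has at most $31n$ vertices. Every key is a target set.

Conversely, let $T$ be a target set. Replace each vertex of $T\setminus S$ by the two premise elements of the implication to which it belongs. This gives $K\subseteq S$ with $|K|\le2|T|$. Let $X$ consist of:

* the elements of $\mathrm{cl}(K)$;
* the vertices $w$ whose premises lie in $\mathrm{cl}(K)$;
* the three new vertices of every diode leaving one of the preceding vertices.

Then $T\subseteq X$. An element outside $X$ has no neighbour in $X$, because $\mathrm{cl}(K)$ is closed. A vertex $w$ outside $X$ has at most one neighbour in $X$. In a diode outside $X$, the vertices $a,b$ have no neighbour in $X$, and $c$ has at most one.

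Activation therefore never leaves $X$, so $\mathrm{cl}(K)=S$. The minimum target set size lies between $\kappa(\Sigma)/2$ and $\kappa(\Sigma)$, and Theorem 1 proves part (2). ∎

The circuits of Lemma 5 have unbounded depth and reuse gates. Our argument does not give polynomial hardness for MMSA on formulas or on circuits of constant depth.
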